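\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\BA}{\mathbb A}
\newcommand{\BC}{\mathbb C}
\newcommand{\BF}{\mathbb F}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BR}{\mathbb R}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CO}{\mathcal O}
\newcommand{\CL}{\mathcal L}
\newcommand{\CT}{\mathcal T}
\newcommand{\CX}{\mathcal X}
\newcommand{\sk}{\mathsf k}
\newcommand{\sE}{\mathsf E}
\newcommand{\der}{\mathrm{der}}
\newcommand{\el}{\mathrm{ell}}
\newcommand{\vr}{\mathrm{vr}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\Tr}{Trans}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ind}{Ind}
\def\<{\langle}
\def\>{\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
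\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Endoscopy for deep level Deligne-Lusztig representations]{Endoscopic character identities for deep level Deligne-Lusztig representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the deep level Deligne-Lusztig representations of an unramified almost simple $p$-adic group satisfy the endoscopic character identities. No condition is imposed on the prime $p$, on the $p$-adic field, or on the character of the elliptic torus. As a consequence, the supercuspidal representations constructed by Liu, Nie and Yu form stable packets which transfer as the local Langlands conjecture predicts, also at bad primes.
\end{abstract}
\maketitle

\section{Introduction}

Let $k$ be a finite extension of $\BQ_p$ with residue field $\BF_q$. Let $G$ be an almost simple group over $k$ which is unramified, that is, quasi-split and split over an unramified extension. Let $T\subseteq G$ be an unramified elliptic maximal torus with absolute Weyl group $W$, and let $F$ be the Frobenius map. The embeddings $j:T\to G$ that are stably conjugate to the inclusion form, modulo $G(k)$-conjugacy, the finite abelian group
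\[J_G=\ker(H^1(k,T)\to H^1(k,G)).\]
Each $j$ determines a point of the Bruhat-Tits building and hence a parahoric subgroup $K_j\subseteq G(k)$.

For a smooth character $\phi$ of $T(k)$, let $R_j(\phi)$ be Lusztig's deep level Deligne-Lusztig representation of $K_j$, always formed with a convex Borel subgroup. Liu, Nie and Yu \cite{LNY26a,LNY26b} proved that, if $\phi$ has trivial stabilizer in $W^F$, then
\[\pi_j(\phi)=\epsilon_j\cdot\text{c-ind}_{K_j}^{G(k)}R_j(\phi)\]
is an irreducible supercuspidal representation for a suitable sign $\epsilon_j$. This holds for every $p$, whether or not $\phi$ has a Howe factorization. One expects $\{\pi_j(\phi)\}_{j\in J_G}$ to be an $L$-packet whose parameter has centralizer $\widehat T^F$. In terms of harmonic analysis, this asks for stability and for the endoscopic character identities. The known proofs of these identities pass to the Lie algebra through a logarithm, and they break down when $p$ is small.

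\subsection{The main results}
Let $G_\el$ be the set of strongly regular elliptic elements of $G(k)$. Extend the character of $R_j(\phi)$ by zero, and define a function on $G_\el$ by the finite sum
\[\Theta_{j,\phi}(\delta)=\sum_{g\in G(k)/K_j}\tr(g^{-1}\delta g\mid R_j(\phi)).\]
In the situation above, $\epsilon_j\Theta_{j,\phi}$ is the character of $\pi_j(\phi)$. We put $S^G_\phi=\sum_{j\in J_G}\Theta_{j,\phi}$.

An element $\kappa\in\widehat T^F$ defines a character of $J_G$ and an unramified elliptic endoscopic group $H\supseteq T$. Write $\Tr$ for the Langlands-Shelstad transfer of stable functions from $H_\el$ to $G_\el$, normalized as in \S\ref{subsec:transfer}.

\begin{theorem}\label{intro-main}
For every smooth character $\phi$ of $T(k)$ and every $\kappa\in\widehat T^F$, the function $S^H_\phi$ is stable, and
\[\Tr(S^H_\phi)=\sum_{j\in J_G}\kappa(j)\,\Theta_{j,\phi}.\]
\end{theorem}

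For regular characters we obtain identities on the whole group.

\begin{theorem}\label{intro-packet}
Assume $\phi$ has trivial stabilizer in $W^F$.
\begin{enumerate}
\item The representations $\pi_j(\phi)$, $j\in J_G$, are pairwise non-isomorphic and have the same formal degree, and the sign $\epsilon_G=\epsilon_j$ is independent of $j$. The sum of their characters is a stable distribution. The same holds for $H$.
\item If $f^H$ is a transfer of $f\in C_c^\infty(G(k))$, then
\[\epsilon_G\sum_{j\in J_G}\kappa(j)\tr\pi_j(\phi)(f)=\epsilon_H\sum_{j\in J_H}\tr\pi_j(\phi)(f^H).\]
\end{enumerate}
\end{theorem}

In depth zero, stability and transfer are due to DeBacker-Reeder \cite{DR09}, Kazhdan-Varshavsky \cite{KV12} and Kaletha \cite{Ka11}. For the regular supercuspidal packets of \cite{Ka19} they are due to Fintzen-Kaletha-Spice \cite{FKS23}, and Chan-Oi \cite{CO25} identified the unramified ones among these packets with deep level Deligne-Lusztig representations for large $q$. All these results assume that $p$ is not small. For classical groups, the packets of \cite{Ar13} satisfy the identities for all $p$, but their members are not given by an explicit construction. Theorem \ref{intro-main} covers, for example, spin groups over $\BQ_2$ and $E_8$ over $\BQ_2$, $\BQ_3$ and $\BQ_5$, in every depth. We do not treat inner forms or local fields of positive characteristic.

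\subsection{The strategy and organization}
The two sides of Theorem \ref{intro-main} agree on very regular elements, and for large $q$ these elements carry almost all of the elliptic norm. So the difference is small. As in \cite{He92} and \cite{CO25}, one would like to conclude by integrality, but the transfer of a virtual character is only known to have complex coefficients.

We obtain a substitute for integrality from automorphic multiplicities on $G$. The input is a discrete Eisenstein term in the trace formula for cyclic base change of $H$, whose coefficient is explicit. For $\GL_n$ this is how automorphic induction is constructed in \cite{AC89}. Two further ingredients are needed. The first is a formula for twisted characters of principal series at very regular elements, valid for all $p$. The second is that no cusp form shares the Hecke eigenvalues of the Eisenstein term. Here we use that a proper endoscopic group has no factor of type $G_2$, $F_4$ or $E_8$. Finally, small $q$ is reached by congruences along unramified extensions of large prime degree, a device also used in \cite{CF26}.

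In \S\ref{sec:pre} we fix notation and recall the results we use. In \S\ref{sec:red} we reduce to large residue fields and generic characters. The two ingredients are proved in \S\ref{sec:twisted} and \S\ref{sec:cusp}. In \S\ref{sec:trace} we compare the trace formulas, and in \S\ref{sec:proof} we deduce the main theorems.

\section{Preliminaries}\label{sec:pre}
We identify $\overline\BQ_\ell$ with $\BC$. Compact groups carry their probability measure, and test functions are viewed as measures. Let $\varpi$ be a uniformizer of $k$ and put $X=X_*(T)$. The symbols $O(1)$, $o(1)$ and $\gg$ refer to $q\to\infty$. They are uniform in $k$ and in all characters, once the root data, their Frobenius actions and the integer $n$ below are fixed.

In \S\ref{subsec:ell} and \S\ref{subsec:DL}, $G$ may be any unramified group with anisotropic center, for instance an elliptic endoscopic group.

\subsection{The elliptic inner product}\label{subsec:ell}
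For class functions on $G_\el$ we put
\[\<\Psi,\Psi'\>=\sum_{T'}\frac1{|N_{G(k)}(T')/T'(k)|}\int_{T'(k)}|D_G(t)|\,\Psi(t)\overline{\Psi'(t)}\,dt,\]
where $T'$ runs over the conjugacy classes of elliptic maximal tori and $D_G$ is the Weyl discriminant. If $\pi$ is irreducible supercuspidal and $\pi'$ has finite length, then $\<\Theta_{\pi'},\Theta_\pi\>$ is the multiplicity of $\pi$ in $\pi'$.

The stable class of $\delta\in G_\el$, with centralizer $T_\delta$, consists of $|H^1(k,T_\delta)|/|H^1(k,G)|$ conjugacy classes \cite[\S10]{Ko86}. Averaging over them defines the orthogonal projection $P$ onto stable functions.

\subsection{Deep level Deligne-Lusztig characters}\label{subsec:DL}
Fix $j$, an integer $r$ at least the depth of $\phi$, and a convex Borel subgroup $j(T)U$ as in \cite[\S2.4]{LNY26b}. Let $G_r\supseteq T_r,U_r$ be the depth $r$ Moy-Prasad quotients of the positive loop groups, and put $Y=\{g\in G_r;\ g^{-1}F(g)\in FU_r\}$. Writing $\CL$ for Lefschetz numbers, we have
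\begin{equation}\label{eq:DL}
\tr(g\mid R_j(\phi))=|T_r^F|^{-1}\sum_{t\in T_r^F}\phi(t)^{-1}\CL((g,t),Y).
\end{equation}

A compact element of an unramified maximal torus is \emph{very regular} if none of its root values is congruent to $1$ modulo $\varpi$. Let $T_\vr\subseteq T(k)$ be the set of such elements. It has measure $1-o(1)$. We use two facts.
\begin{enumerate}
\item[(D1)] If $\delta\in G_\el$ is very regular, then $\Theta_{j,\phi}(\delta)=\sum\phi(t)$, summed over the $t\in T(k)$ such that $j(t)$ is $G(k)$-conjugate to $\delta$.
\item[(D2)] If $\phi$ has trivial stabilizer in $W^F$, then $\pm\Theta_{j,\phi}$ is the character of an irreducible supercuspidal representation.
\end{enumerate}
The first is \cite[Theorem 1.2]{CI21}, summed over $G(k)/K_j$. The second is \cite[Theorem 1.4]{LNY26b}.

\begin{lemma}\label{approx}
Assume $\phi$ has trivial stabilizer in $W^F$. Outside the conjugates of $j(T_\vr)$, the function $\Theta_{j,\phi}$ has norm $o(1)$. If $\|\Psi\|=O(1)$, then
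\[\<\Psi,\Theta_{j,\phi}\>=\int_{T_\vr}\Psi(j(t))\phi(t)^{-1}dt+o(1).\]
For large $q$ the functions $\Theta_{j,\phi}$, $j\in J_G$, are orthonormal.
\end{lemma}
\begin{proof}
By (D1), the integral is exactly the contribution of the conjugates of $j(T_\vr)$. For $\Psi=\Theta_{j',\phi}$ it equals $\delta_{jj'}+o(1)$, since the $W^F$-conjugates of $\phi$ are distinct. By (D2), $\|\Theta_{j,\phi}\|=1$ and $\<\Theta_{j',\phi},\Theta_{j,\phi}\>\in\BZ$. All assertions follow.
\end{proof}
The proof works with $T_\vr$ replaced by any $W^F$-stable open subset of measure $1-o(1)$. So for an endoscopic group we may, and will, use the set $T_\vr$ defined by $G$.

\subsection{Endoscopic transfer}\label{subsec:transfer}
Let $\kappa\in\widehat T^F$. The group $H$ has dual group $\widehat H=Z_{\widehat G}(\kappa)^\circ$, with the outer action of Frobenius induced by $F$. We fix an admissible embedding $T\subseteq H$ and an unramified embedding ${}^LH\to{}^LG$, see \cite{Ha93}. As $Z(\widehat H)^F$ is finite, there is an integer $n$ such that $G$, $H$ and $T$ split over the unramified extension $E/k$ of degree $n$, and the embedding comes from a map
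\begin{equation}\label{eq:Lemb}
\widehat H\rtimes\Gal(E/k)\to\widehat G\rtimes\Gal(E/k).
\end{equation}
We fix such an $n$ and write $N$ for the norm of $E/k$.

Let $\Delta$ be the transfer factor of \cite{LS87}. For $T$ take unramified $\chi$-data and $a$-data consisting of units. On pairs $(t,t)$ with $t\in T(k)$, the terms $\Delta_I$ and $\Delta_{III_1}$ are constant, and $\Delta_{III_2}$ is an unramified character of $T(k)$, hence trivial. We normalize $\Delta$ by $\Delta(t,t)=\Delta_{II}(t)\Delta_{IV}(t)$. Then
\begin{equation}\label{eq:Delta}
\Delta(t,j(t))=\kappa(j)\qquad(t\in T_\vr\cap G_\el),
\end{equation}
which also fixes the sign in the Tate-Nakayama pairing. For a stable function $S$ on $H_\el$ put
\[\Tr(S)(\delta)=\sum_\gamma\Delta(\gamma,\delta)\frac{|D_H(\gamma)|}{|D_G(\delta)|}S(\gamma),\]
where $\gamma$ runs over stable classes. If $\kappa$ is central, then $H=G$ and $\Tr$ is the identity.

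The outer automorphism group $\Out$ of the endoscopic datum embeds in $N_W(W_H)/W_H$. Each $\omega\in\Out$ acts on stable functions by a $k$-automorphism of $H$, followed by multiplication by an unramified character and a scalar of absolute value one. By \cite[Proposition 3.5]{Ar96} or \cite[I.4.17]{MW16},
\begin{equation}\label{eq:isom}
\|\Tr(S)\|^2=c\sum_{\omega\in\Out}\<\omega S,S\>,
\end{equation}
where $c>0$ depends only on the root data and their Frobenius actions.

We will prove the following two identities, the first of them for $G$ and for $H$:
\begin{align}
P\,\Theta_{j,\phi}&=|J_G|^{-1}S^G_\phi,\tag{S}\\
\Tr(S^H_\phi)&=\textstyle\sum_{j\in J_G}\kappa(j)\Theta_{j,\phi}.\tag{E}
\end{align}
Together they give Theorem \ref{intro-main}. By (D1) and \eqref{eq:Delta}, both hold at every very regular $\delta$. Indeed, the two sides of (S) equal $|J_G|^{-1}\sum_t\phi(t)$, and the two sides of (E) equal $\sum_t\Delta(t,\delta)\phi(t)$, where $t\in T(k)$ runs over the stable conjugates of $\delta$.

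\section{Reduction to large residue fields}\label{sec:red}
We call $\phi$ \emph{generic} if, for all $1\ne w\in W$, the character $\phi\circ N\circ(w-1)^2$ is nontrivial on the Teichm\"uller subgroup $T(\BF_{q^n})\subseteq T(E)$. This depends only on $\phi_0=\phi|_{T(\BF_q)}$, and it implies that $\phi$ has trivial stabilizer in $W^F$. Each $N\circ(w-1)^2$ is a nonzero homomorphism of $\BF_q$-tori, so a proportion $1-o(1)$ of all $\phi_0$ is generic.

Let $m\equiv1\bmod n$ be a prime and $k_m/k$ the unramified extension of degree $m$. Passing to $k_m$ changes neither the Frobenius action on the root data nor the groups $J_G$ and $J_H$. We define the representations $R_j$ over $k_m$ by means of the $k$-group $\Res_{k_m/k}G$ and its Borel subgroup $B^m$, where $B=j(T)U$, and likewise for $H$. The Frobenius map sends the root $\alpha$ of the $i$-th factor to the root $F\alpha$ of the next factor. Hence $B^m$ is convex, and (D1) and (D2) hold over $k_m$. The advantage of this choice is that the cyclic permutation $\tau$ of the factors acts on the resulting variety $Y_m$, with fixed locus $Y$.

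\begin{proposition}\label{reduction}
Suppose that \textup{(S)} and \textup{(E)} hold for all generic characters of $T(k_m)$, for all large primes $m\equiv1\bmod n$. Then they hold for all characters of $T(k)$.
\end{proposition}
\begin{proof}
We argue first for (S) and then for (E), in two steps.

Step 1: we remove genericity over $k_m$. Fix $\delta$ and the restriction of $\phi$ to the pro-$p$ radical of $T(k_m)$. By \cite[Theorem 3.2]{DL76}, $\CL((g,t),Y_m)$ vanishes unless the prime-to-$p$ parts of $g$ and $t^{-1}$ are geometrically conjugate. At most $|W|$ elements of $T$ are geometrically conjugate to the prime-to-$p$ part of $\delta$. By \eqref{eq:DL}, the difference of the two sides at $\delta$ is therefore a linear combination of at most $|W|$ functions $\phi_0\mapsto\phi_0(s)$. By the uncertainty principle for finite abelian groups, a nonzero such combination is nonzero on a proportion at least $1/|W|$ of all $\phi_0$. So for large $m$ the difference vanishes identically.

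Step 2: we descend to $k$. Fix $\phi$ and $\delta$ over $k$. Let $m$ be large and congruent to $1$ modulo a sufficiently divisible integer. We work modulo a prime above $m$.

Let $g\in K_j$, and consider \eqref{eq:DL} for $Y_m$ and $\phi_m=\phi\circ N_{k_m/k}$. The summands are constant on $\tau$-orbits, and the order of the finite torus is congruent to $|T_r^F|$. For $t$ fixed by $\tau$ we have $\phi_m(t)=\phi(t)^m=\phi(t)$ and
\[\CL((g,t),Y_m)\equiv\CL((g,t)\tau,Y_m)=\CL((g,t),Y),\]
again by \cite[Theorem 3.2]{DL76}. Hence
\begin{equation}\label{eq:cong}
\tr(g\mid R_j(\phi_m))\equiv\tr(g\mid R_j(\phi)).
\end{equation}
The element $\delta$ remains elliptic over $k_m$. By Lang's theorem, the $\tau$-fixed cosets in the sum defining $\Theta_{j,\phi_m}(\delta)$ are those in $G(k)/K_j$. Thus $\Theta_{j,\phi_m}(\delta)\equiv\Theta_{j,\phi}(\delta)$, and likewise for $H$.

The conjugacy classes in the stable class of $\delta$ are the same over $k$ and $k_m$, and so are the stable classes $\gamma$ matching $\delta$. The coefficient $z$ of $S(\gamma)$ in $\Tr(S)(\delta)$ is a root of unity times a power of $p^{1/2}$. Over $k_m$ it becomes $z^m$. To see this, note that $k_m$ is linearly disjoint from the splitting field of $T_\delta$, so we can keep the $a$-data and compose the $\chi$-data with norms. Then all cocycles in the definition of $\Delta$ are replaced by their restrictions, and every pairing and absolute value is raised to the $m$-th power. Finally $z^m\equiv z$ by the choice of $m$.

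So the identity at $\delta$ holds modulo infinitely many primes, and hence it holds.
\end{proof}

\section{Twisted characters of principal series}\label{sec:twisted}
In this section $H$ is any unramified reductive group over $k$, and $T$ is any maximal torus split by the unramified extension $E/k$ of degree $n$. Let $\sigma$ be a generator of $\Gal(E/k)$. Put $T^0=T(\CO_E)$ and $X'=X_*(T\cap H_\der)$, and write $X_\sigma$, $X'_\sigma$ for the coinvariants.

Let $\chi$ be a $\sigma$-invariant unitary character of $T(E)$ such that $\chi\circ(w-1)^2$ is nontrivial on $T^0$ for all $1\ne w\in W_H$. This condition passes to Levi subgroups. It implies that the restriction of $\chi$ to $T^0\cap H_\der$ has trivial stabilizer in $W_H$. So the principal series $I(\chi)$ is irreducible, even on $H_\der(E)$. It extends to $H(E)\rtimes\<\sigma\>$, and we denote the character of an extension by $\Theta_\chi$.

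Suppose $T$ is anisotropic. The norm map sends the strongly regular elliptic classes in $H(E)\sigma$ to stable classes in $H_\el$. Pulling back the measures $|D_H(t)|dt$ defines the twisted elliptic inner product. The orthogonality relations \cite[\S7.3]{Wa18} say that
\begin{equation}\label{eq:orth}
\|\Theta_\chi\|^2=|\det(1-\sigma\mid X)|=|X_\sigma|,
\end{equation}
and that non-isomorphic representations $I(\chi)$ have orthogonal twisted characters. If $T$ is only elliptic, the same theorem applies to each twisted space $H_\der(E)y$ with $y\in T(E)\sigma$, and gives the square norm $|X'_\sigma|$.

\subsection{Values at very regular elements}
Let $\CX$ be the set of $x\in N_H(T)(E)\sigma$ such that $x^n=1$ and $X^x$ has the same rank as $X^\sigma$. An element of $T^0\rtimes\<x\>$ is called very regular if its first positive power lying in $T^0$ is very regular.

\begin{proposition}\label{twisted}
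Let $q$ be large and $x\in\CX$. There are roots of unity $c_\psi(x)$, indexed by the $x$-invariant characters $\psi\in W_H\cdot\chi|_{T^0}$, such that
\[\Theta_\chi(\delta x)=\sum_\psi c_\psi(x)\psi(\delta)\]
for all $\delta\in T^0$ with $\delta x$ very regular.
\end{proposition}
\begin{proof}
We use induction on $n$, for all groups at once. The case $H=T$ is trivial, and the case $n=1$ follows from it by Step 1.

Step 1: reduction to elliptic $T$. Let $L$ be the centralizer of the split part of $T$, and $Q$ a parabolic $k$-subgroup with Levi factor $L$. Then $I(\chi)$, with its action of $\sigma$, is induced from $Q(E)$. The fixed points of a very regular $\delta x$ on $(H/Q)(E)$ are the $x$-stable cosets $\dot wQ$ with $w\in W_H/W_L$. By the twisted van Dijk formula \cite{Le17}, $\Theta_\chi(\delta x)$ is the sum of the twisted characters for $L$ at the elements $\dot w^{-1}\delta x\dot w$, all Jacobians being units. The elements $\dot w^{-1}x\dot w$ belong to the set $\CX$ of $L$. Moreover, if $x$ fixes $w\chi|_{T^0}$, then $w^{-1}xw$ acts on $X$ as $\sigma$, so $x$ fixes $\dot wQ$. Thus the statement for $L$ implies the statement for $H$. From now on $T$ is elliptic and $n>1$.

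Step 2: integrality. Put $\Gamma=T^0\rtimes\<x\>$. The very regular elements form a compact subset of $\Gamma$. On this subset $\Theta_\chi$ is the character of a finite dimensional representation $V$ of $\Gamma$, namely the invariants of a small compact open subgroup normalized by $\Gamma$. For a family $\theta=(\theta_\alpha)$ of characters of $\BF_{q^n}^\times$, indexed by the roots, put
\[D_\theta(y)=\det\Big(1-y\ \Big|\ \bigoplus_\alpha\Ind_{T^0}^\Gamma\theta_\alpha\circ\alpha\Big)=\prod_\alpha\prod_{i=1}^{n/d}\big(1-\theta_\alpha\alpha(x^iy^dx^{-i})\big),\]
where $d$ is the order of $y$ modulo $T^0$. This is a virtual character of $\Gamma$ with values $O(1)$. It is supported on the very regular elements, and it vanishes at none of them when the $\theta_\alpha$ are faithful. For an $x$-invariant character $\psi$ of $T^0$ and $y\in\<x\>$, the integral
\[b_\theta(y,\psi)=\int_{T^0}\Theta_\chi(\delta y)D_\theta(\delta y)\psi(\delta)^{-1}d\delta\]
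is the trace of $y$ on the $\psi$-eigenspace of $V\otimes D_\theta$. Therefore:
\begin{enumerate}
\item[(a)] $b_\theta(x,\psi)\in\BZ[e^{2\pi i/n}]$, and its Galois conjugates are the $b_\theta(x^a,\psi)$ with $a\in(\BZ/n)^\times$;
\item[(b)] $b_\theta(x,\psi)^l\equiv b_\theta(x^l,\psi)\bmod l$ for every prime $l$.
\end{enumerate}

On a coset $T^0y$, expand $D_\theta$ as $1$ plus $O(1)$ signed characters of $T^0$. Each of these is a product of some $\theta_\alpha$, composed with nonzero homomorphisms of $\BF_q$-tori from a finite list. As $\theta$ varies, it is thus uniformly distributed in a group of order $\gg q$. Let $\Theta_y(\delta)$ be $\Theta_\chi(\delta y)$ if $\delta y$ is very regular and $0$ otherwise, and let $\widehat\Theta_y$ be its Fourier transform on $T^0$. Parseval's identity gives:
\begin{enumerate}
\item[(c)] if $\|\Theta_y\|_2=O(1)$, then $b_\theta(y,\psi)=\widehat\Theta_y(\psi)+o(1)$ for a proportion $1-o(1)$ of all $\theta$.
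\end{enumerate}

Step 3: an upper bound. The set $T^0H_\der(E)x$ contains an element $x_0=\varpi^\lambda\sigma$. Since $N\lambda\in(X')^\sigma=0$, we have $x_0\in\CX$. If $x$ is $W_H$-conjugate to $\sigma$ as an automorphism of $X$, then after conjugation we may assume $x=x_0$. Otherwise $x$ fixes no character in $W_H\cdot\chi|_{T^0}$, and we must show that $\Theta_x=0$.

Put $x_\mu=\varpi^\mu x_0$, where $\mu$ runs over representatives of $X'_\sigma$. Let $a\in(\BZ/n)^\times$. As $n$ kills $X'_\sigma$, the elements $x_\mu^a$ represent the components of the set of classes in the twisted torus $(T\cap H_\der)(E)x_0^a$. The Weyl group of this twisted torus is $W_H^\sigma$. Apply the orthogonality relation to $H_\der(E)\delta x_0^a$ and average over $\delta\in T^0$. We get
\begin{equation}\label{eq:bound}
\frac1{|W_H^\sigma|}\sum_\mu\|\Theta_{x_\mu^a}\|_2^2+\frac1{|W_H|}\|\Theta_{x^a}\|_2^2\le|X'_\sigma|,
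\end{equation}
where the second term is omitted if $x=x_0$.

Step 4: a lower bound. Let $l$ be a prime dividing $n$, and let $\psi$ run over $W_H^\sigma\cdot\chi|_{T^0}$. The induction hypothesis, over the extension of $k$ of degree $l$, shows that $b_\theta(x_\mu^l,\psi)=c_\psi(x_\mu^l)$ for a proportion $1-o(1)$ of all $\theta$. Fix $\theta$ for which this and (c) hold for all $\mu$, $\psi$ and $y=x_\mu^a$. By (b), the numbers $b_\theta(x_\mu,\psi)$ are nonzero.

By (a), the mean over $a$ of $|b_\theta(x_\mu^a,\psi)|^2$ is a rational number with bounded denominator. By the inequality of arithmetic and geometric means it is at least $1$. On the other hand, (c), Bessel's inequality and \eqref{eq:bound} show that the average of these means over $(\mu,\psi)$ is at most $1+o(1)$. So for large $q$ each mean equals $1$. Then all conjugates of $c_\psi(x_\mu):=b_\theta(x_\mu,\psi)$ have absolute value $1$, and it is a root of unity.

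Step 5: the remainder. Put $\Psi_a=\Theta_{x^a}-\sum_\psi b_\theta(x^a,\psi)\psi$, the sum being empty if $x\ne x_0$. By Step 4 and \eqref{eq:bound} we have $\|\Psi_a\|_2=o(1)$. For any $\theta'$ and any $x$-invariant character $\psi'$, the integrals
\[\int_{T^0}\Psi_a(\delta)D_{\theta'}(\delta x^a)\psi'(\delta)^{-1}d\delta,\qquad a\in(\BZ/n)^\times,\]
are the conjugates of one algebraic integer. They are $o(1)$, so they vanish. Hence $\Psi_1(\delta)D_{\theta'}(\delta x)=0$ for all $\delta$. Taking $\theta'$ faithful finishes the proof.
\end{proof}

\subsection{A choice of extension}
Assume $T$ is anisotropic and $\sigma=F$. The elements $\varpi^\lambda\sigma$, $\lambda\in X_\sigma$, lie in $\CX$.

\begin{corollary}\label{extension}
Let $q$ be large and $\phi$ generic. The character $\psi=\phi\circ N$ of $T^0$ has a $\sigma$-invariant extension $\chi$ to $T(E)$ for which $\sum_{\lambda\in X_\sigma}c_\psi(\varpi^\lambda\sigma)\ne0$.
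\end{corollary}
\begin{proof}
There are $|X_\sigma|$ such extensions, and the $I(\chi)$ are pairwise non-isomorphic. Each gives a vector $(c_\psi(\varpi^\lambda\sigma))_\lambda\in\BC^{X_\sigma}$. By Proposition \ref{twisted} and invariance under $W_H^\sigma$, the very regular classes in $T(E)\sigma$ contribute to $\<\Theta_\chi,\Theta_{\chi'}\>$ the inner product of the two vectors, up to $o(1)$. By \eqref{eq:orth}, the other classes contribute $o(1)$. So the vectors are nearly orthogonal and form a basis. They cannot all be orthogonal to $(1,\dots,1)$.
\end{proof}

\section{A vanishing result for cusp forms}\label{sec:cusp}
We return to $G$ and $H$, with $\kappa$ not central. In this section we regard them as split groups over a number field $\sE$. Let $\xi$ be a unitary character of $T(\sE)\backslash T(\BA_\sE)$ with Satake parameters $\xi(u)\in\widehat T$. Assume
\begin{equation}\tag{$*$}
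\parbox{0.8\textwidth}{for every $0\ne\lambda\in X$, the Hecke character $\xi\circ\lambda$ is nontrivial on the unit circle at some complex place.}
\end{equation}
These Hecke characters have infinite order. By Hecke's theorem, the $\xi(u)$ are equidistributed for Dirichlet density in the maximal compact subgroup $\widehat T_c$.

\begin{proposition}\label{no-cusp}
Let $M\supseteq T$ be a Levi subgroup of $H$. Let $\Pi$ be a unitary discrete automorphic representation of $M(\BA_\sE)$ whose Satake parameter at almost every place $u$ meets $W\cdot\xi(u)$. Then $M=T$ and $\Pi\in W\cdot\xi$.
\end{proposition}

The element of $W$ may vary with $u$, so the hypothesis does not determine the $L$-functions of $\Pi$. We get around this by looking only at the places where $\xi(u)$ is close to $1$. For a family $(a_u)$ we write $a_u\rightsquigarrow a$ if $a_u$ tends to $a$ as $\xi(u)$ tends to $1$.

\begin{lemma}\label{fejer}
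Let $A_u$ be unitary $d\times d$ matrices with $A_u\rightsquigarrow1$. Suppose that, as $s\to1^+$, the Euler products
\[L_\lambda(s)=\prod_u\det\big(1-\lambda(\xi(u))A_uq_u^{-s}\big)^{-1},\qquad\lambda\in X,\]
remain bounded, except that one of them may be $O((s-1)^{-1})$. Then $d\le1$.
\end{lemma}
\begin{proof}
Let $K\ge0$ be a Fej\'er kernel on $\widehat T_c$. It has integral $1$, and its finitely many Fourier coefficients lie in $[0,1]$. Taking logarithms, we obtain
\[\operatorname{Re}\sum_uK(\xi(u))\tr(A_u)q_u^{-s}\le\log\frac1{s-1}+\text{const}.\]
Let $\varepsilon>0$. If $K$ is sufficiently concentrated near $1$, equidistribution shows that the left side exceeds $(d-\varepsilon)\log\frac1{s-1}$ for $s$ close to $1$.
\end{proof}

\begin{lemma}\label{L-functions}
Let $\Pi$ be a unitary cuspidal representation whose Satake parameters $c_u$ are compact for almost all $u$.
\begin{enumerate}
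\item If the group is $\GL_d$ and $c_u\rightsquigarrow1$ modulo scalars, then $d=1$.
\item Suppose the group is a maximal Levi subgroup $L$ of a split simply connected group. Let $r_1,r_2,\dots$ be the graded pieces of the dual nilradical. If $c_u\rightsquigarrow1$, then $\dim r_1=1$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By \cite{JS81}, the partial $L$-function of $\Pi\times\Pi^\vee$ twisted by $\xi\circ\lambda$ is holomorphic at $s=1$ for $\lambda\ne0$, and has a simple pole for $\lambda=0$. Lemma \ref{fejer} gives $d^2\le1$.

(2) We use Eisenstein series as in \cite{Ki99}. Let $\Pi_\lambda$ be the twist of $\Pi$ by $\xi\circ\lambda$, composed with the fundamental weight defining $L$. The global intertwining operator is the product of finitely many local operators and of
\[\prod_iL^S(is,\Pi_\lambda,r_i)/L^S(1+is,\Pi_\lambda,r_i).\]
At $s=1$ it has at most a simple pole, and a pole occurs only if $\Pi_\lambda$ is fixed by the nontrivial element of the relative Weyl group of $L$ \cite[IV.3.11--12]{MW95}. That element inverts the connected center of $L$, so this happens for at most one $\lambda$. Each local operator has a matrix coefficient which does not vanish at $s=1$. Since the $c_u$ are compact, every factor other than $L^S(s,\Pi_\lambda,r_1)$ converges absolutely at $s=1$. So Lemma \ref{fejer} applies to $A_u=r_1(c_u)$.
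\end{proof}

\begin{proof}[Proof of Proposition \ref{no-cusp}]
The Satake parameters $c_u$ of $\Pi$ are compact, so $\Pi$ is not residual. Moreover $c_u\rightsquigarrow1$. Suppose $M\ne T$.

Case (1): $M$ has a simple factor of classical type. Restricting cusp forms gives a cuspidal representation $\Pi_1$ of the simply connected cover of this factor, with the same two properties.

In type $A$, extend $\Pi_1$ to a unitary cuspidal representation of $\GL_d$ by \cite[Theorem 4.13]{HS12}. This contradicts Lemma \ref{L-functions}(1). In type $C$, Lemma \ref{L-functions}(2) for $\GL_1\times\mathrm{Sp}_{2d}\subseteq\mathrm{Sp}_{2d+2}$ gives a contradiction.

In types $B$ and $D$, extend $\Pi_1$ to a unitary cuspidal representation $\Pi_2$ of $\mathrm{GSpin}_d$. Its Satake parameters are compact and $\rightsquigarrow1$ modulo scalars. By \cite[Theorem 0.1]{CFK24}, every cuspidal representation of a split general spin group has a weak automorphic transfer to the general linear group along the standard representation. The cuspidal support of the transfer of $\Pi_2$ is unitary, and by Lemma \ref{L-functions}(1) it consists of Hecke characters. Twist $\Pi_2$ so that one of these is trivial. Then its Satake parameters $\rightsquigarrow1$, contradicting Lemma \ref{L-functions}(2) for $\mathrm{GSpin}_d\subseteq\mathrm{Spin}_{d+2}$.

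Case (2): all simple factors of $M$ are exceptional. Since $G$ is almost simple over $k$, $\kappa$ is noncentral in every simple factor of $\widehat G$. So the roots of $\widehat M$ form a proper closed subsystem in each such factor. A factor of $\widehat M$ must then be a Levi subsystem of type $E_6$ or $E_7$. It lies in a root subsystem of $\widehat G$ of type $E_7$ or $E_8$ respectively. Let $L$ be the corresponding maximal Levi subgroup of the simply connected group of that type. The inclusion of its cocharacter lattice into $X$ gives a homomorphism $L\to M$. Restricting cusp forms along it contradicts Lemma \ref{L-functions}(2), as $\dim r_1$ is $27$ or $56$.

Hence $M=T$. The closure of the set of pairs $(\xi(u),c_u)$ is a subgroup of $\widehat T_c\times\widehat T_c$. It surjects onto the first factor and is contained in the union of the graphs of the $w\in W$. So its identity component is one of these graphs. It contains no element $(1,z)$ with $z\ne1$, so it is connected. Therefore $\Pi\in W\cdot\xi$.
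\end{proof}

\section{A comparison of trace formulas}\label{sec:trace}
Assume $\kappa$ is not central. The main result of this section is the following substitute for integrality.

\begin{proposition}\label{discrete}
There is a finite set $\Lambda\subseteq\BR$ with the following property. For every large prime $m\equiv1\bmod n$ and every generic character $\phi$ of $T(k_m)$, there is a stable function $S$ on the elliptic set of $H(k_m)$ such that
\begin{enumerate}
\item $S=S^H_\phi$ on $T_\vr$;
\item $\|S\|^2=|J_H|$;
\item $|\<S,\Theta_\pi\>|\in\Lambda$ for all irreducible supercuspidal $\pi$ of $H(k_m)$, and $|\<\Tr(S),\Theta_\pi\>|\in\Lambda$ for all irreducible supercuspidal $\pi$ of $G(k_m)$.
\end{enumerate}
\end{proposition}

\subsection{The global fields}
There is a totally imaginary number field $\sk_1$ with a place $v_0$ of completion $k$, and an everywhere unramified cyclic extension $\sE_1/\sk_1$ of degree $n$ in which $v_0$ is inert. Indeed, realize $E/k$ as a completion of a Galois extension of number fields and pass to the decomposition field. Then make a totally imaginary base extension which splits $v_0$ and absorbs the local extensions at the ramified places. Choose a second place $v_1$ with the same Frobenius element $\sigma$ and with large residue field. Denote the local extension at $v_1$ by $E'/k'$.

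For each $m$ choose an extension $\sk/\sk_1$ of degree $m$ in which $v_0$ is inert and $v_1$ splits completely. Put $\sE=\sE_1\sk$. We write $v_0$ and $v_1$ also for places of $\sk$ above them. Their completions are $k_m$ and $k'$. The action of $\Gal(\sE/\sk)=\<\sigma\>$ on the root data defines quasi-split groups $G$, $H$, $T$ over $\sk$, and \eqref{eq:Lemb} makes $H$ an endoscopic group of $G$. All of these are unramified at every finite place.

\subsection{The place $v_1$ and the Hecke character}
The choices at $v_1$ are made once, independently of $m$ and $\phi$. Fix a generic character $\phi_1$ of $T(k')$ of depth zero, and an extension $\chi_1$ as in Corollary \ref{extension}.

Let $\Omega\subseteq T(k')$ be the set of very regular elements whose reduction has trivial stabilizer in $W$. Its complement is a finite union of open subgroups and has small measure. So the virtual characters of depth zero supported on $\Omega$ span all depth zero functions on $\Omega$, and the $W^F$-conjugates of $\phi_1$ are linearly independent on $\Omega$. Hence there is a virtual character $\eta$ supported on $\Omega$ such that
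\begin{equation}\label{eq:eta}
\int\eta\cdot\phi_1\ne0,\qquad\int\eta\cdot w\phi_1=0\quad(1\ne w\in W^F).
\end{equation}

Push the measure $\eta(t)dt$ forward along $j\in J_G$ and average it under conjugation by a compact open subgroup. This gives a test function $f_{1,j}$ on $G(k')$. For every irreducible $\pi'$,
\[\tr\pi'(f_{1,j})=\int\eta(t)\Theta_{\pi'}(j(t))\,dt\in\BZ,\]
because on $\Omega$ the function $\Theta_{\pi'}\circ j$ is the character of a finite dimensional representation of $T(k')$. Put $f_1=\sum_j\kappa(j)^{-1}f_{1,j}$. Define $f_1'$ on $H(k')$ in the same way from $T\subseteq H$. Define $\tilde f_1$ on $H(E')\sigma$ from the mean over $\lambda\in X_\sigma$ of the measures $\eta(N\delta)d\delta$ on $T(\CO_{E'})\varpi^\lambda\sigma$. Then $\tilde f_1$ matches $f_1'$, and its twisted orbital integrals are constant on stable classes.

\begin{lemma}\label{hecke}
For large $m$ there is a $\sigma$-invariant unitary character $\xi$ of $T(\sE)\backslash T(\BA_\sE)$ which satisfies $(*)$, is unramified at all finite places other than $v_0$ and $v_1$, equals $\chi_1$ at $v_1$, and agrees with $\phi\circ N$ on the maximal compact subgroup at $v_0$.
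\end{lemma}
\begin{proof}
Put $C=T(\sE)\backslash T(\BA_\sE)$. As $v_1$ is inert, Tate-Nakayama theory identifies $X_\sigma=\widehat H^{-1}(\<\sigma\>,T(E'))$ with $\widehat H^{-1}(\<\sigma\>,C)$. So some $\sigma$-invariant unitary character of $C$ agrees with $\chi_1$ on $X_\sigma$. We correct it by a character of $T(\sk)\backslash T(\BA_\sk)$ composed with $N$.

As $\sE/\sk$ is unramified, every $\sigma$-invariant character of the maximal compact subgroup of $T(\BA_\sE)$ factors through $N$. The maximal compact subgroup of $T(\BA_\sk)$ meets $T(\sk)$ in a finite group, which embeds at each complex place. So we can prescribe the restriction of $\xi$ to the maximal compact subgroups at all places of $\sk$ except one complex place. There are at least $m$ complex places, so we can also arrange $(*)$.
\end{proof}
Let $\chi_0$ be the component of $\xi$ at $v_0$.

\subsection{The test functions}
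We now define $f$ on $G(\BA_\sk)$, $f'$ on $H(\BA_\sk)$ and $\tilde f$ on $H(\BA_\sE)\sigma$. Their components at $v_1$ are $f_1$, $f_1'$ and $\tilde f_1$. At every other place, $f'_v$ is a transfer of $f_v$. A function is called cuspidal if its non-elliptic regular orbital integrals vanish.

At $v_0$, let $f_0$ be either $0$ or a matrix coefficient with trace $1$ on a given irreducible supercuspidal $\pi$ and trace $0$ on all other irreducible representations. It has a cuspidal transfer $f_0'$. Let $\tilde f_0$ be \emph{any} cuspidal function whose stable twisted orbital integrals are the stable orbital integrals of $f_0'$ at the norms. These functions exist by \cite{Wa97}, \cite{Ng10} and \cite[I.4.11]{MW16}.

At any other finite place $v$, choose $u\mid v$ and a $W$-invariant regular function $h_u$ on $\widehat T$, equal to $1$ for almost all $v$. It defines spherical functions on $G(\sE_u)$ and $H(\sE_u)$. The latter gives $\tilde f_v$, and their images under the base change homomorphisms are $f_v$ and $f'_v$. These functions match by the fundamental lemmas, which hold at every unramified $p$-adic place \cite{Cl90,La90,Ha95,Ng10}.

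At infinity let $f_\infty$ be any $K$-finite function. All archimedean places are complex and split in $\sE$. The Paley-Wiener theorems \cite{CD90,DM08} give $K$-finite functions $f'_\infty$ and $\tilde f_\infty$ with the same traces on principal series, and these match $f_\infty$.

We impose one more condition, to remove the other endoscopic groups. Only the finitely many elliptic endoscopic data $H'$ unramified outside $\{v_0,v_1\}$ can receive a nonzero transfer \cite[\S7]{Ko86}. Let $s$ be the semisimple element of such a datum. Over $\sE$ the datum is given by a homomorphism from the Galois group to $\pi_0(Z_{\widehat G}(s))$. Suppose this homomorphism is nontrivial. By Chebotarev's theorem and equidistribution, there is a place $u$ of $\sE$, split over $\sk$, where Frobenius has nontrivial image and $\xi(u)$ is strongly regular. All Satake parameters at $u$ coming from $H'$ lie in $Z_{\widehat G}(s)\smallsetminus Z_{\widehat G}(s)^\circ$, so they are not strongly regular. We require $h_u$ to be a multiple of a fixed function which vanishes at all such elements and equals $1$ at $\xi(u)$. Then $f$ has zero transfer to $H'$.

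\subsection{The geometric sides}
We write $\doteq$ for equality up to a scalar of absolute value one that does not depend on the test functions. This absorbs the normalizations of the local transfer factors. The discrete part of the twisted trace formula is
\begin{equation}\label{eq:disc}
I_{\rm disc}(\tilde f)=\sum_M\frac{|W_M|}{|W_H|}\sum_{s}|\det(s-1\mid\mathfrak a_M)|^{-1}\tr\big(M(s)\rho_M(s,\tilde f)\big).
\end{equation}
Here $M\supseteq T$ runs over the Levi subgroups of $H_\sE$, and $s$ runs over the twisted Weyl elements normalizing $M$ which have no nonzero fixed vector in $\mathfrak a_M$. The representation $\rho_M$ is induced from the discrete spectrum of $M$, and $M(s)$ is a unitary intertwining operator.

\begin{lemma}\label{geometric}
We have $\tr(f\mid L^2_{\rm cusp}(G(\sk)\backslash G(\BA_\sk)))\doteq C\cdot I_{\rm disc}(\tilde f)$, where $C>0$ is independent of $m$ and $\phi$.
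\end{lemma}
\begin{proof}
At $v_1$ all our functions are supported on strongly regular elliptic elements. At $v_0$, the function $f_0$ is supercuspidal and $\tilde f_0$ is cuspidal. By the simple trace formulas \cite[Theorem 7.1]{Ar88}, the two expressions equal the strongly regular elliptic sums $T^G(f)$ and $T^{\tilde H}(\tilde f)$. These sums are stabilized in \cite[Theorem 6.4.C]{KS99} and \cite[\S4.3]{La99}. The resulting coefficients depend only on the root data with their $\sigma$-action, since the relevant groups $\ker^1$ vanish when there is an inert place.

Consider $T^G(f)$. Only endoscopic data inflated from $\widehat G\rtimes\<\sigma\>$ remain. They are determined by their localizations at $v_1$, and have the same automorphisms there. By \eqref{eq:Delta} and orthogonality of the characters of $J_G$, the function $f_1$ transfers to zero on every datum other than $H$, and to $|J_G|\sum_{\omega\in\Out}\omega f_1'$ on $H$. The stable elliptic sum $ST^H$ and the transfers at the other places are $\Out$-invariant. Hence
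\[T^G(f)\doteq\iota(G,H)\,|J_G|\,|\Out|\,ST^H(f').\]

Consider $T^{\tilde H}(\tilde f)$. The twisted orbital integrals of $\tilde f_1$ are constant on stable classes, and the centralizers are anisotropic at $v_1$. So only the principal endoscopic datum contributes. Thus $T^{\tilde H}(\tilde f)$ is a positive constant times the part of $ST^H(f')$ given by the $\gamma\in H(\sk)$ that are norms at every place.

This part is all of $ST^H(f')$. Indeed, a contributing $\gamma$ is a norm at every $v\ne v_0$ and is elliptic at $v_0$. By \cite[Proposition 2.5.3]{La99}, it is a norm at $v_0$ if and only if it is killed there by the characters attached to $H^1(\<\sigma\>,Z(\widehat H))$. These extend to automorphic characters which are trivial on all local norms, so the product formula gives the claim.
\end{proof}

\subsection{The spectral sides}
Both sides of Lemma \ref{geometric} are absolutely convergent sums of traces of unitary representations \cite{Mu89}. Vary the $h_u$. By the Stone-Weierstrass theorem, we may keep only the terms whose Satake parameters over $\sE$ are $\widehat G$-conjugate to $\xi(u)$ at all finite $u\nmid v_0v_1$.

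By Proposition \ref{no-cusp}, the surviving terms of \eqref{eq:disc} have $M=T$. They are induced from those $w\xi$, $w\in W$, which are fixed by some $s\in W_H\sigma$. Apply Proposition \ref{twisted} at $v_1$ to the maximal torus of $H$ on which Frobenius acts by $s$. It shows that the local factor at $v_1$ is a linear combination of the integrals $\int\eta\cdot w'\phi_1$ with $w'\in W_Hw\cap W^F$. By \eqref{eq:eta} this factor vanishes unless $w\in W_H$. By Corollary \ref{extension}, $\Theta_{\chi_1}(\tilde f_1)\ne0$. The terms with $w\in W_H$ are all equal, so the surviving part of \eqref{eq:disc} is
\[\doteq|X_\sigma|^{-1}\,\Theta_{\chi_0}(\tilde f_0)\,\Theta_{\chi_1}(\tilde f_1)\,\tr\pi_\infty(f_\infty)\prod_uh_u(\xi(u)).\]
Here $\pi_\infty$ is the unitary principal series of the complex group $G(\sk_\infty)$ defined by $\xi_\infty$. It is irreducible.

Now vary $f_\infty$ and use linear independence of characters \cite[Lemma 6.1]{LL79}. We obtain
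\begin{equation}\label{eq:key}
\sum_{j\in J_G}\kappa(j)^{-1}n_j\doteq C'\,\Theta_{\chi_0}(\tilde f_0),\qquad
n_j=\sum_\Sigma\tr\Sigma_{v_0}(f_0)\tr\Sigma_{v_1}(f_{1,j})\in\BZ.
\end{equation}
The constant $C'>0$ is independent of $m$ and $\phi$. The last sum is finite. It runs, with multiplicity, over the cuspidal representations $\Sigma$ of $G(\BA_\sk)$ with $\Sigma_\infty=\pi_\infty$ and with the above Satake parameters.

\begin{proof}[Proof of Proposition \ref{discrete}]
Take $f_0=0$. Then \eqref{eq:key} says that $\Theta_{\chi_0}$ kills every cuspidal function with vanishing stable twisted orbital integrals. So on the elliptic set $\Theta_{\chi_0}$ is the pullback, under the norm map, of a stable function $S$. We set $S=0$ outside the norms.

By Proposition \ref{twisted}, $S=\sum_{w\in W_H^F}c_w\,w\phi$ on $T_\vr$, with roots of unity $c_w$. Since $S$ is $W_H^F$-invariant, the $c_w$ are equal. Dividing $S$ by their common value gives (1).

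The restriction $H^1(k_m,H)\to H^1(\sE_{v_0},H)$ is induced by the norm on $\pi_1(H)$. It is trivial because $N$ kills $X$. So an elliptic norm $\gamma$ has $|H^1(k_m,T_\gamma)|$ twisted classes above it. Comparing with \S\ref{subsec:ell} and using \eqref{eq:orth}, we get $\|S\|^2=|X_\sigma|/|H^1(k_m,H)|=|J_H|$. This is (2).

Now let $f_0$ be attached to $\pi$. The Weyl integration formulas give $\Theta_{\chi_0}(\tilde f_0)\doteq\<\Tr(S),\Theta_\pi\>$. By (2) and \eqref{eq:isom} this is bounded, independently of $m$, $\phi$ and $\pi$. So the left side of \eqref{eq:key} is bounded. We may replace $\kappa$ by $\kappa^a$, for $a$ prime to the order of $\kappa$, without changing $H$, $\xi$ or the integers $n_j$. Hence all Galois conjugates of the left side are bounded. It is an integer of a fixed cyclotomic field, so it lies in a fixed finite set. This proves (3) for $G$.

For $H$, repeat the comparison with $(G,\kappa)$ replaced by $(H,1)$, keeping $\eta$ and $\xi$. Proposition \ref{no-cusp} still applies because $W_H\subseteq W$.
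\end{proof}

\section{The character identities}\label{sec:proof}
By Proposition \ref{reduction}, in proving (S) and (E) we may work over $k_m$ with $m$ large and $\phi$ generic. We abbreviate $\Theta_j=\Theta_{j,\phi}$.

\subsection{Stability}
The use of Hecke operators here follows an idea of Fu \cite{Fu24}.

\begin{proposition}\label{stable}
The identity \textup{(S)} holds for $G$ and for $H$.
\end{proposition}
\begin{proof}
The argument is the same for both groups. Let $\mu$ be the sum of the highest roots of the simple factors of $\widehat G$, and $V$ the irreducible representation of highest weight $\mu$. Its weights generate the coroot lattice of $G$. For $\delta\in G_\el$ and $\lambda$ in the coroot lattice of $T_\delta$, let $\delta_\lambda$ be the stable conjugate of $\delta$ whose invariant is the image of $\lambda$ in $H^1(k_m,T_\delta)$. Every stable conjugate arises in this way. Put
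\[(\CT\Psi)(\delta)=\sum_\lambda\dim V[\lambda]\cdot\Psi(\delta_\lambda).\]
By \cite[Theorem 6.5.2]{HKW22} with $b=1$, the operator $\CT$ preserves the restrictions to $G_\el$ of virtual characters of finite length.

On each stable class $\CT$ is diagonalizable. Its eigenvalues are traces on $V$ of elements of bounded order, and the eigenvalue $\dim V$ occurs only for constant functions. So $P$ is a polynomial in $\CT$ with rational coefficients independent of $m$. Hence the numbers $\<P\Theta_j,\Theta_{j'}\>$ are rational with bounded denominator.

As (S) holds on very regular elements, Lemma \ref{approx} gives $\<P\Theta_j,\Theta_{j'}\>=|J_G|^{-1}+o(1)$. For large $m$ the error is therefore zero. Then
\[\|P\Theta_j\|^2=\<P\Theta_j,\Theta_j\>=|J_G|^{-1}=\sum_{j'}|\<P\Theta_j,\Theta_{j'}\>|^2.\]
Equality in Bessel's inequality gives (S).
\end{proof}

\subsection{Proof of Theorem \ref{intro-main}}
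It remains to prove (E) for noncentral $\kappa$. Let $S$ be as in Proposition \ref{discrete}.

By (1) and Lemma \ref{approx}, we have $\<S,\Theta_j\>=1+o(1)$ for $j\in J_H$. Since $\Lambda$ is finite, (3) forces $|\<S,\Theta_j\>|=1$ for large $m$. By (2) and Bessel's inequality, $S$ lies in the span of the $\Theta_j$. These functions are linearly independent on the stable conjugates of $T_\vr$, so (1) gives $S=S^H_\phi$.

Let $1\ne\omega\in\Out$. Up to a scalar of absolute value one, $\omega S$ is an integral combination of supercuspidal characters. So $|\<\omega S,S\>|\in\BZ$. By (D1), the restriction of $\omega S$ to $T_\vr$ is a combination of characters $w\phi$ with $w\in W^F\smallsetminus W_H$. By Lemma \ref{approx}, $\<\omega S,S\>=o(1)$, so it vanishes. Now \eqref{eq:isom} shows that $\|\Tr(S)\|^2=c\,|J_H|$ is independent of $m$.

The transfer is a bounded operator, and it maps functions vanishing on the stable conjugates of $T_\vr$ to functions whose norm is controlled by \eqref{eq:isom}. By Lemma \ref{approx}, $\Tr(S)$ therefore has norm $o(1)$ outside the very regular set. On that set it equals $\sum_j\kappa(j)\Theta_j$. Hence $\|\Tr(S)\|^2=|J_G|+o(1)$, and so
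\[\|\Tr(S)\|^2=|J_G|.\]

Finally, $\<\Tr(S),\Theta_j\>=\kappa(j)+o(1)$ for $j\in J_G$. By (3) these numbers have absolute value $1$ for large $m$. So $\Tr(S)$ lies in the span of the $\Theta_j$, and its values at very regular elements show that the coefficients are $\kappa(j)$. This proves (E). \qed

\subsection{Proof of Theorem \ref{intro-packet}}
We return to the field $k$. Let $f_j$ be a matrix coefficient with trace $1$ on $\pi_j(\phi)$, so that $f_j(1)$ is the formal degree. By (S), the stable orbital integrals of $\epsilon_jf_j$ do not depend on $j$. They determine the value at $1$ by \cite[\S3]{Ko88}. So neither the sign nor the formal degree depends on $j$.

Suppose $\pi_j(\phi)\cong\pi_{j'}(\phi)$. Then $R_j(\phi)$ and ${}^gR_{j'}(\phi)$ have nonzero inner product on $K_j\cap gK_{j'}g^{-1}$ for some $g\in G(k)$. By \eqref{eq:cong} and counting $\tau$-orbits, this inner product is congruent modulo $m$ to its analogue for $\phi_m$. So $\pi_j(\phi_m)\cong\pi_{j'}(\phi_m)$ for infinitely many $m$. The character $\phi_m$ still has trivial stabilizer in $W^F$, and Lemma \ref{approx} gives $j=j'$. The same arguments apply to $H$.

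By \cite[Theorems 6.1 and 6.2]{Ar96}, a linear combination of elliptic tempered characters that is stable on the elliptic set is a stable distribution, and a transfer identity between such combinations extends from the elliptic set to the whole group. The remaining assertions thus follow from Theorem \ref{intro-main}. \qed

\end{document}
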